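\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[T1]{fontenc}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\non}{\mathrm{non}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\Clop}{\mathrm{Clop}}
\newcommand{\har}{{\upharpoonright}}
\newcommand{\baire}{\omega^\omega}
\newcommand{\cantor}{2^\omega}
\newcommand{\val}[1]{\llbracket #1\rrbracket}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

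\title[Fubini products of submeasures]{Fubini products of submeasures and forcing with large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Fubini products of exhaustive submeasures, along arbitrary ordinals, which are again exhaustive. This gives ccc, $\baire$-bounding iterations of any length which cofinally often cover the old reals by countably many closed null sets. We compute Cicho\'n's diagram in the extensions. In particular, the configuration of the Laver model and its dual are consistent with any two regular uncountable cardinals in place of $\aleph_1$ and $\aleph_2$. We also show that, consistently with arbitrarily large continuum, the strong measure zero sets are exactly the sets of size less than the continuum.
\end{abstract}

\subjclass[2020]{03E17, 03E35, 03E40, 28A60}
\keywords{iterated forcing, Maharam algebras, Cicho\'n's diagram, closed null sets}

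\maketitle

\section{Introduction}

A $\sigma$-ideal $\I$ on a Polish space determines the forcing $\mathbb{P}_\I$ with $\I$-positive Borel sets, and iterations of such forcings are described by Fubini products. Zapletal \cite[Theorem 5.1.6]{Zpl} proved that, for iterable $\sigma$-ideals, a countable support iteration of countable length is equivalent to the forcing associated with the Fubini product. Sabok \cite{Sabok} studied products of $\omega$ many definable $\sigma$-ideals generated by closed sets and showed that every positive analytic set contains a positive $\mathbf{G}_\delta$ cube. One of his examples is the $\sigma$-ideal $\E$ generated by the closed null sets, considered earlier by Bartoszy\'nski and Shelah \cite{BaSh}.

The main use of these iterations is to separate cardinal invariants. For the invariants of the meager ideal $\M$ and the null ideal $\N$ they lead to the following result.

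\begin{theorem}[Bartoszy\'nski, Judah, Shelah, \cite{BJS}]
Every assignment of the values $\aleph_1,\aleph_2$ to the cardinals in Cicho\'n's diagram is consistent, provided that it respects the inequalities of the diagram and the equalities $\add(\M)=\min\{\bb,\cov(\M)\}$ and $\cof(\M)=\max\{\dd,\non(\M)\}$.
\end{theorem}

A basic limitation of the method is that it cannot make the continuum larger than $\aleph_2$. Finite support iterations can, and they have been used to separate all the independent entries of the diagram \cite{GKS}. However, they add Cohen reals at limit stages and force $\non(\M)\leq\cov(\M)$. Few methods give the opposite inequality together with large continuum. Measure algebras and Brendle's shattered iterations \cite{Brendle} do so by making $\cov(\N)$ large and $\non(\N)$ small, and the creature constructions of \cite{FGKS} have $\dd=\aleph_1$. To our knowledge it has been open whether
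$$\max\{\cov(\M),\cov(\N)\}<\bb,$$
which holds in the Laver model, is consistent with $\bb>\aleph_2$. The same applies to the dual inequality $\dd<\min\{\non(\M),\non(\N)\}$ with $\dd>\aleph_1$.

\medskip

We introduce a Fubini product which yields a ccc forcing at every length and adds no unbounded reals. Our main result is the following.

\begin{theorem}\label{main}
For every regular uncountable cardinal $\kappa$ there is a ccc, $\baire$-bounding forcing which preserves the values of $\bb$ and $\dd$, and forces $\cc=(\kappa^{\aleph_0})^V$ and
\begin{gather*}
\cov(\N)=\non(\N)=\cov(\E)=\non(\E)=\kappa,\\
\add(\N)=\add(\M)=\min\{\kappa,\bb\},\qquad \non(\M)=\max\{\kappa,\bb\},\\
\cov(\M)=\min\{\kappa,\dd\},\qquad \cof(\M)=\cof(\N)=\max\{\kappa,\dd\}.
\end{gather*}
\end{theorem}

Nothing is assumed about the ground model, so $\kappa$ can be placed anywhere relative to $\bb$ and $\dd$. This answers both questions.

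\begin{corollary}\label{laver}
Assume GCH and let $\kappa<\lambda$ be regular uncountable cardinals. Each of the following holds in a ccc extension:
\begin{itemize}
\item[(i)] $\add(\N)=\cov(\N)=\cov(\M)=\cov(\E)=\non(\N)=\kappa$ and $\bb=\cc=\lambda$,
\item[(ii)] $\add(\N)=\dd=\kappa$ and $\cov(\N)=\non(\N)=\non(\E)=\cc=\lambda$.
\end{itemize}
\end{corollary}

For $\kappa=\aleph_1$ and $\lambda=\aleph_2$, clause (i) is the configuration of the Laver model.

\medskip

Goldstern, Judah and Shelah \cite{GJS} used a countable support iteration to get a model of $\cc=\aleph_2$ in which the strong measure zero sets are the sets of size at most $\aleph_1$. Our forcing removes the bound on the continuum here as well.

\begin{theorem}\label{smz}
Assume CH. Let $\kappa>\aleph_1$ be regular with $\lambda^{\aleph_0}<\kappa$ for all $\lambda<\kappa$. In the extension from Theorem \ref{main} we have $\cc=\kappa$, and a subset of $\cantor$ has strong measure zero if and only if its size is less than $\cc$.
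\end{theorem}

The forcing is a Maharam algebra. Talagrand \cite{Talagrand} constructed the first Maharam algebra which is not a measure algebra, building on work of Roberts \cite{Roberts} and Farah \cite{Farah}. Such algebras cannot be combined side by side, since the product of two nonatomic Maharam algebras adds a Cohen real \cite{FV}. In Theorem \ref{product} we show that any well-ordered sequence of exhaustive submeasures has an exhaustive product which satisfies the Fubini theorem at every cut of the index set.

Several ideas in the proof come from \cite{Roberts} and \cite{Talagrand}. Sets with holes in many consecutive intervals of coordinates were used by Roberts. From Talagrand we take the downward recursion in which the holes are measured by the submeasure of the next level, the weights with small exponents, and the final passage to an ultrafilter limit. The new ingredient is that a cover is chosen adaptively, and a point is charged only for the part of the cover which it activates. This builds the Fubini inequality into the definition and allows us to prove exhaustivity by transfinite induction. It also requires a new proof that the submeasure is nonzero.

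\medskip

The product is constructed in Sections \ref{sec:traps}--\ref{sec:products}. Theorem \ref{main} and Corollary \ref{laver} are proved in Section \ref{sec:E}, and Theorem \ref{smz} in Section \ref{sec:smz}.

\section{Notation}

For the cardinal invariants and the inequalities of Cicho\'n's diagram see \cite{BaJu} or \cite{Blass}.

A \textit{submeasure} on a Boolean algebra is a monotone subadditive function $\nu$ into $[0,1]$ with $\nu(0)=0$. It is \textit{normalized} if $\nu(1)=1$, and \textit{exhaustive} if $\nu(a_n)\to0$ for every disjoint sequence $\langle a_n:n<\omega\rangle$. A \textit{Maharam algebra} is a complete Boolean algebra with a strictly positive submeasure $\nu$ such that $\nu(b_n)\to0$ whenever $b_n$ decreases to $0$.

We use the following standard facts \cite[\S393]{Fremlin}. If $\nu$ is a nonzero exhaustive submeasure on a Boolean algebra, then the completion with respect to the pseudometric $\nu(a\triangle b)$, with the continuous extension of $\nu$, is a Maharam algebra. Every Maharam algebra is ccc and weakly distributive, hence $\baire$-bounding. Its submeasure is countably subadditive and continuous along monotone sequences. Consequently $\nu(\limsup_n b_n)\geq\inf_n\nu(b_n)$, and the Borel--Cantelli lemma holds: if $\sum_n\nu(b_n)<\infty$, then $\limsup_nb_n=0$.

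\begin{lemma}[Folklore]\label{cauchy}
Let $\nu$ be an exhaustive submeasure on the clopen subsets of a compact space and let $D_i$, $i<\omega$, be clopen.
\begin{itemize}
\item[(i)] If the sets $D_i$ increase and $\varepsilon>0$, then there is $m$ such that $\nu(D_i\setminus D_m)<\varepsilon$ for all $i$.
\item[(ii)] If each point belongs to only finitely many $D_i$, then $\nu(D_i)\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
A failure of (i) gives a disjoint sequence of sets of submeasure at least $\varepsilon$. For (ii), fix $\varepsilon>0$ and use (i) to find sets $F_n=D_n\cup\dots\cup D_{m(n)}$ with $\nu(D_i\setminus F_n)<\varepsilon2^{-n-1}$ for all $i\geq n$. Since $\bigcap_nF_n=\emptyset$, there is $N$ with $\bigcap_{n\leq N}F_n=\emptyset$. For $i\geq N$ we have $D_i=\bigcup_{n\leq N}(D_i\setminus F_n)$, so $\nu(D_i)<\varepsilon$.
\end{proof}

Let $\langle X_\xi:\xi<\kappa\rangle$ be nonempty compact zero-dimensional spaces. For $\alpha\leq\beta\leq\kappa$ put
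$$X_{\alpha,\beta}=\prod_{\alpha\leq\xi<\beta}X_\xi,\qquad X^\alpha=X_{\alpha,\kappa}.$$
The empty product has one point. We identify a subset of $X_{\alpha,\beta}$ with its preimage in $X^\alpha$, and we say that such a set is \textit{determined below $\beta$}. For $Y\subseteq X^\alpha$ and $u\in X_{\alpha,\beta}$ we write $Y_u=\{y\in X^\beta:u^\smallfrown y\in Y\}$. A clopen set $Y$ depends on finitely many coordinates, and the map $u\mapsto Y_u$ is locally constant with finitely many values.

\section{Systems of traps}\label{sec:traps}

In this section and the next two we prove the following theorem.

\begin{theorem}\label{product}
There are integers $N_k$, $k\geq1$, with the following property. Let $\kappa$ be an ordinal and, for $\xi<\kappa$, let $\mu_\xi$ be a normalized exhaustive submeasure on $\Clop(X_\xi)$. Then there are exhaustive submeasures $\nu_\alpha$ on $\Clop(X^\alpha)$, $\alpha\leq\kappa$, such that $\nu_\alpha(X^\alpha)>1/2$ and the following hold for all $\alpha\leq\beta\leq\kappa$ and all clopen $Y\subseteq X^\alpha$.
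\begin{itemize}
\item[(a)] If $\alpha<\kappa$ and $C\subseteq X_\alpha$ is clopen, then
$$\min\{\mu_\alpha(C),1/2\}\leq\nu_\alpha(C)\leq\mu_\alpha(C).$$
\item[(b)] $\nu_\alpha(Y)\leq\max\{\nu_\beta(Y_u):u\in X_{\alpha,\beta}\}$.
\item[(c)] If $\nu_\alpha(Y)<t/2$, then $\nu_\alpha(\{u\in X_{\alpha,\beta}:\nu_\beta(Y_u)>t\})\leq t$.
\item[(d)] Let $\alpha\leq\alpha_0<\dots<\alpha_{N_k}\leq\kappa$. For $1\leq i\leq N_k$ let $H_i\subseteq X^\alpha$ be a clopen set, determined below $\alpha_i$, such that $\nu_{\alpha_{i-1}}((H_i)_u)>2^{-k}$ for all $u\in X_{\alpha,\alpha_{i-1}}$. Then $\nu_\alpha(X^\alpha\setminus\bigcup_iH_i)\leq2^{-k}$.
\end{itemize}
\end{theorem}

From (b) and subadditivity we get, for every $t\geq0$,
\begin{equation}\label{fubini}
\nu_\alpha(Y)\leq t+\nu_\alpha(\{u\in X_{\alpha,\beta}:\nu_\beta(Y_u)>t\}).
\end{equation}
Thus (b) and (c) are the two halves of the Fubini theorem: a set is small if and only if most of its sections are small. Clause (d) plays the role of the second Borel--Cantelli lemma.

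Informally, the submeasure of $Y$ is the value of a game. Eve builds a point coordinate by coordinate. Adam watches her and buys traps on the way, each with several holes in the future coordinates. He wins if the point is outside $Y$ or misses all the holes of one of his traps. The submeasure of $Y$ is the least budget with which he can win.

\medskip

We first fix the prices. For $l,n\geq1$ put
$$J_l=2^{l+5},\qquad\varepsilon_l=\frac{2^{-l}}{l+5},\qquad w_l(n)=\max\{2^{-l},(J_l/n)^{\varepsilon_l}\}.$$
Let $N_l=J_l\,2^{l/\varepsilon_l}$. Then $w_l(N_l)=2^{-l}$ and $N_{l+1}\geq2N_l$. Note that
\begin{itemize}
\item[(W1)] $w_l(n)\geq2^{-l}$, and if $w_l(n)<1$, then $n>J_l$,
\item[(W2)] if $R\geq1$ and $m\geq n/R$, then $w_l(m)\leq R^{\varepsilon_l}w_l(n)$.
\end{itemize}

Fix an integer $p\geq1$. The next two definitions form a downward recursion on $k=p+1,p,\dots,1$. At stage $k$ it produces functions $\varphi^k_\alpha$ on $\Clop(X^\alpha)$ for all $\alpha\leq\kappa$.

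\begin{definition}
A \textit{trap} on $X^\alpha$ consists of ordinals $\alpha\leq\alpha_0<\dots<\alpha_n\leq\kappa$ with $n\geq1$, a clopen set $A\subseteq X^\alpha$ determined below $\alpha_0$, and clopen sets $H_1,\dots,H_n\subseteq X^\alpha$ with $H_i$ determined below $\alpha_i$. It is also marked as being of one of the following kinds.
\begin{itemize}
\item A \textit{simple trap} has $n=1$, $\alpha_1=\alpha_0+1$ and $H_1=\{z:z(\alpha_0)\notin C\}$ for a clopen $C\subseteq X_{\alpha_0}$. Its \textit{weight} is $\mu_{\alpha_0}(C)$.
\item A \textit{trap of level $l$}, where $1\leq l\leq p$, satisfies $\varphi^{l+1}_{\alpha_{i-1}}((H_i)_u)>2^{-l}$ for all $i$ and all $u\in X_{\alpha,\alpha_{i-1}}$. Its \textit{weight} is $w_l(n)$.
\end{itemize}
We call $\alpha_0$ the \textit{start} of the trap, $[\alpha_{i-1},\alpha_i)$ its \textit{intervals}, and $H_i$ its \textit{holes}. A point $z$ \textit{activates} the trap if $z\in A$. The trap \textit{catches} $z$ if $z\in A\setminus\bigcup_iH_i$.
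\end{definition}

\begin{definition}
A \textit{$k$-system} on $X^\alpha$ is a finite indexed family of traps, each of which is simple or of level at least $k$. It \textit{covers} $Y$ if each point of $Y$ is caught by one of its traps. Its \textit{cost} is the maximum, over $z\in X^\alpha$, of the total weight of the traps activated by $z$. Let $\varphi^k_\alpha(Y)$ be the infimum of $1$ and the costs of the $k$-systems which cover $Y$.
\end{definition}

Each $\varphi^k_\alpha$ is a submeasure, because we can join two systems. Clearly $\varphi^k_\alpha\leq\varphi^{k+1}_\alpha$. We always discard traps which no point activates. So, by (W1), in a system of cost less than $1$ each trap of level $l$ has more than $J_l$ intervals.

Suppose we are given a trap on $X^\alpha$, a point $u\in X_{\alpha,\gamma}$, and some consecutive intervals of the trap which begin at or after $\gamma$. Keep only these intervals, and replace $A$ and the corresponding holes by their sections at $u$. The result is a trap on $X^\gamma$ of the same kind, which we call a \textit{piece at $u$}. If the original trap catches $u^\smallfrown y$, then the piece catches $y$.

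\section{Escaping the traps}\label{sec:escape}

We now show that Adam cannot cover the whole space cheaply. Put $c_k=2^{-2^{-k}}$, so that $c_1=2^{-1/2}$.

\begin{lemma}\label{escape}
For $1\leq k\leq p+1$ and $\alpha\leq\kappa$ we have $\varphi^k_\alpha(X^\alpha)\geq c_k$.
\end{lemma}

Here is the idea. Eve aims at the hole of level $k$ which ends first. She reaches it unless Adam commits a definite weight to stop her, and he can afford this only a bounded number of times. Each attempt uses up only a small fraction of the intervals of any trap which she has not yet escaped.

\begin{proof}
We use downward induction on $k$. A $(p+1)$-system consists of simple traps. If its cost is less than $1$, we build a point $z$ which is not caught, by recursion on the coordinates. The traps with start $\xi$ activated by $z\har\xi$ have total weight less than $\mu_\xi(X_\xi)$, so we can choose $z(\xi)$ outside all their sets $C$.

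Let $k\leq p$ and suppose that a $k$-system $\Sy$ of cost less than $c_k$ covers $X^\alpha$. Put
$$J=J_k,\qquad\eta=2^{-k-2},\qquad\rho=(2J)^{\varepsilon_{k+1}}=c_{k+1}/c_k\leq2.$$
Call the traps of level $k$ \textit{big} and all the other traps \textit{small}. The \textit{step} of a trap with $n$ intervals is $r=1$ if the trap is simple, and $r=\lfloor n/J\rfloor$ otherwise. In the latter case $n>J$, so $r\geq1$ and $r\geq n/2J$. By (W2), a piece with $r$ intervals of a small trap has at most $\rho$ times the weight of that trap.

\medskip

A \textit{node of length $\gamma$} is an element $u\in X_{\alpha,\gamma}$. We use the following terms.
\begin{itemize}
\item A trap is \textit{active} at $u$ if its start is at most $\gamma$ and $u\in A$.
\item An active trap is \textit{dead} at $u$ if $u\in H_i$ for some $i$ with $\alpha_i\leq\gamma$. Otherwise it is \textit{alive}.
\item An interval $[\alpha_{i-1},\alpha_i)$ is \textit{used} at $u$ if $\alpha_{i-1}<\gamma$.
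\item The node $u$ is \textit{$j$-safe} if each simple trap alive at $u$ has no used interval, and each other trap alive at $u$ has at most $jr$ used intervals, where $r$ is its step.
\item The \textit{score} of $u$ is the total weight of the active traps plus the total weight of the dead traps.
\end{itemize}
The score is less than $2$ and does not decrease when a node is extended. The node of length $\alpha$ is $0$-safe. Moreover,
\begin{equation}\label{nofull}
\mbox{if $j<J$, then no node of length $\kappa$ is $j$-safe.}
\end{equation}
Indeed, at such a node all intervals are used. If it were $j$-safe, no trap would be alive, and so $\Sy$ would not catch it.

\medskip

\textbf{1. Moves.} Let $u$ be a $j$-safe node of length $\gamma$, where $j<J$, and let $\gamma<\beta\leq\kappa$. Each trap alive at $u$ has at least $r$ unused intervals. Call a trap \textit{new} if its start is greater than $\gamma$. For $y\in X^\gamma$ let $\tau(y)$ be the least $\xi$ such that the new traps active at $u^\smallfrown(y\har\xi)$ have total weight at least $\eta$. If there is no such $\xi$, put $\tau(y)=\infty$. The set $\{y:\tau(y)>\xi\}$ is clopen and determined below $\xi$.

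Define a $(k+1)$-system $\Sy(u,\beta)$ on $X^\gamma$ as follows. From each small trap which is new or alive at $u$, take the piece at $u$ formed by its first $r$ unused intervals, provided that they all end at or before $\beta$. For a new trap with start $\xi$, also intersect the set $A$ of the piece with $\{y:\tau(y)>\xi\}$. Let $W(u,\beta)$ be the total weight of the small traps alive at $u$ which contribute a piece. The new traps whose pieces are activated by a given $y$ have total weight less than $\eta$. Hence
\begin{equation}\label{cost}
\mathrm{cost}\,\Sy(u,\beta)<\rho c_k=c_{k+1},\qquad
\mathrm{cost}\,\Sy(u,\beta)\leq2(W(u,\beta)+\eta).
\end{equation}
By the first inequality and the inductive hypothesis, some point of $X^\gamma$ is not caught by $\Sy(u,\beta)$.

Given any such point $y$, put $\delta=\min\{\beta,\tau(y)\}$ and $v=u^\smallfrown(y\har\delta)$. We call this a \textit{move from $u$ towards $\beta$ along $y$}. The move is \textit{interrupted} if $\tau(y)\leq\beta$. It has the following properties.
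\begin{itemize}
\item[(M1)] If the move is interrupted, the score grows by at least $\eta$. If not, it grows by at least $W(u,\beta)$.
\item[(M2)] Each small trap alive at $v$ satisfies the condition in the definition of a $(j+1)$-safe node.
\item[(M3)] If a new big trap is active at $v$, then the move is interrupted and this trap has no used intervals at $v$.
\end{itemize}

The first part of (M1) follows from the definition of $\tau$. For the second, each trap counted in $W(u,\beta)$ is dead at $v$, because $y$ activates its piece and is not caught.

To see (M2), take a small trap alive at $v$. If its start is $\delta$, it has no used intervals. Otherwise it is alive at $u$, or it is new and starts before $\tau(y)$. If the first $r$ of its intervals unused at $u$ all ended at or before $\delta$, it would contribute a piece activated by $y$, and it would be dead at $v$. So the last of these intervals ends after $\delta$. This is impossible for a simple trap starting before $\delta$. For any other trap it means that the move has used at most $r$ further intervals.

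For (M3), a big trap has weight at least $2^{-k}>\eta$. So if it is new, active at $v$ and starts at $\xi$, then $\tau(y)\leq\xi\leq\delta\leq\tau(y)$.

\medskip

\textbf{2. Increasing the score.}

\begin{claim}
If $u$ is $j$-safe and $j+2<J$, then $u$ has a $(j+2)$-safe extension whose score is greater by at least $\eta$.
\end{claim}
\begin{proof}
Let $\gamma$ be the length of $u$. By \eqref{nofull}, $\gamma<\kappa$.

Suppose first that no big trap is alive at $u$. Make a move towards $\kappa$. By (M2) and (M3) the resulting node is $(j+1)$-safe. By \eqref{nofull} the move is interrupted, and we are done by (M1).

Otherwise, among the unused intervals of the big traps alive at $u$, choose $[a,b)$ with the least $b$. Let $T$ be a big trap, alive at $u$, to which it belongs, and let $H$ be the corresponding hole. By minimality, each big trap alive at $u$ has at most one unused interval beginning before $b$. So it has at most $jr+1\leq(j+1)r$ used intervals at any extension of $u$ of length at most $b$. Together with (M2) and (M3), this shows that the first move below ends at a $(j+1)$-safe node and the second at a $(j+2)$-safe node.

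If $a>\gamma$, make a move towards $a$. If it is interrupted, we are done. Otherwise it ends at a node $u'$ of length $a$, and no new big trap has become active. If $a=\gamma$, put $u'=u$.

If $W(u',b)\geq\eta$, make any move from $u'$ towards $b$ and apply (M1). If $W(u',b)<\eta$, then \eqref{cost} gives
$$\mathrm{cost}\,\Sy(u',b)\leq4\eta=2^{-k}<\varphi^{k+1}_a(H_{u'}).$$
So some $y\in H_{u'}$ is not caught by $\Sy(u',b)$. Move towards $b$ along this $y$. If the move is interrupted, apply (M1). If not, it ends at a node of length $b$ which lies in $H$. Then $T$ has died and the score has grown by at least $2^{-k}$.
\end{proof}

Start at the node of length $\alpha$ and apply the Claim $2/\eta=2^{k+3}$ times. This is possible because $2^{k+4}<J$. We get a node of score at least $2$, a contradiction.
\end{proof}

\section{Products of submeasures}\label{sec:products}

The submeasures $\varphi^1_\alpha$ depend on $p$. Fix a nonprincipal ultrafilter $\mathcal{U}$ on the positive integers and put
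$$\nu_\alpha(Y)=\lim_{p\to\mathcal{U}}\varphi^1_\alpha(Y).$$
This is a submeasure, and $\nu_\alpha(X^\alpha)\geq c_1>1/2$ by Lemma \ref{escape}. The next two lemmas complete the proof of Theorem \ref{product}.

\begin{lemma}
The submeasures $\nu_\alpha$ satisfy (a)--(d).
\end{lemma}
\begin{proof}
For (a) and (b) it is enough to prove the inequalities for $\varphi^1$, with $p$ fixed.

(a) The upper bound is given by one simple trap. Suppose a $1$-system of cost less than $\min\{\mu_\alpha(C),1/2\}$ covers $C\times X^{\alpha+1}$. Every point activates the traps with start $\alpha$. The simple ones among them have total weight less than $\mu_\alpha(C)$, so some $x\in C$ lies outside all their sets. Discard these simple traps, drop the first interval of each other trap with start $\alpha$, and pass to pieces at $\langle x\rangle$. The resulting system covers $X^{\alpha+1}$. By (W2) its cost is at most $2^{\varepsilon_1}/2<c_1$, contrary to Lemma \ref{escape}.

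(b) Suppose $\varphi^1_\beta(Y_u)<t\leq1$ for all $u$. Split $X_{\alpha,\beta}$ into finitely many clopen sets $P$ on which $Y_u$ is constant. For each $P$ take a $1$-system on $X^\beta$ of cost less than $t$ covering this section. View its traps as traps on $X^\alpha$ and intersect their sets $A$ with $P$. The union of these systems covers $Y$. A point activates traps from only one of them, so the cost is less than $t$.

(c) We may assume $t<1$. Fix $p$ with $\varphi^1_\alpha(Y)<t/2$ and a $1$-system of cost less than $t/2$ covering $Y$. Call a simple trap \textit{early} if its start is less than $\beta$. Divide each other trap, with $n$ intervals, into two halves at $\alpha_m$, where $m=\lfloor n/2\rfloor$, and call it \textit{early} if $\alpha_m\leq\beta$. Each half has at least $n/3$ intervals, so passing to a half multiplies the weight by at most $3^{\varepsilon_1}<2$.

The early simple traps and the first halves of the other early traps form a system of cost less than $t$. The set $D$ of points which it catches is determined below $\beta$. If $u\in X_{\alpha,\beta}\setminus D$, then no early trap catches an extension of $u$. Hence $Y_u$ is covered by the pieces at $u$ given by the remaining simple traps and the second halves of the other remaining traps. So $\varphi^1_\beta(Y_u)<t$ for $u\notin D$, and therefore
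$$\varphi^1_\alpha(\{u:\varphi^1_\beta(Y_u)\geq t\})<t.$$
Since $Y$ has finitely many sections, for $\mathcal{U}$-almost all $p$ this set contains $\{u:\nu_\beta(Y_u)>t\}$. Now pass to the limit.

(d) Only finitely many sections are involved, and $\varphi^1\leq\varphi^{k+1}$. So for $\mathcal{U}$-almost all $p$ the sets $H_i$, with $A=X^\alpha$, form a trap of level $k$. Its weight is $w_k(N_k)=2^{-k}$.
\end{proof}

\begin{lemma}
Each $\nu_\alpha$ is exhaustive.
\end{lemma}
\begin{proof}
Fix $\alpha$. We show by induction on $\delta\in[\alpha,\kappa]$ that $\nu_\alpha$ is exhaustive on $\Clop(X_{\alpha,\delta})$. The case $\delta=\alpha$ is trivial. Let $E_i$, $i<\omega$, be disjoint clopen sets determined below $\delta$.

\medskip

\textbf{1.} Suppose $\delta=\beta+1$. Given $t>0$, put $D_i=\{u\in X_{\alpha,\beta}:\nu_\beta((E_i)_u)>t\}$. For each $u$ the sets $(E_i)_u$ are disjoint clopen subsets of $X_\beta$. By (a) and the exhaustivity of $\mu_\beta$, the point $u$ belongs to only finitely many $D_i$. The inductive hypothesis and Lemma \ref{cauchy}(ii) give $\nu_\alpha(D_i)\to0$. Hence $\limsup_i\nu_\alpha(E_i)\leq t$ by \eqref{fubini}.

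\medskip

\textbf{2.} Suppose $\delta$ is a limit ordinal. Fix $k\geq1$ and put $\theta=2^{-k}$ and $N=N_k$. We choose ordinals $\alpha=\alpha_0<\dots<\alpha_N<\delta$ and integers $0=i_0<\dots<i_N$. Given $\alpha_j$ and $i_j$, let
$$U_j^m=\bigcup_{i_j\leq i<m}E_i,\qquad
D_j^m=\{u\in X_{\alpha,\alpha_j}:\nu_{\alpha_j}((U_j^m)_u)>\theta\}.$$
The sets $D_j^m$ are clopen and increase with $m$. By the inductive hypothesis and Lemma \ref{cauchy}(i) there is $i_{j+1}>i_j$ such that
$$\nu_\alpha(D_j^m\setminus D_j^{i_{j+1}})<\theta/N\quad\mbox{for all }m.$$
Pick $\alpha_{j+1}\in(\alpha_j,\delta)$ such that $U_j^{i_{j+1}}$ is determined below $\alpha_{j+1}$, and put
$$H_{j+1}=U_j^{i_{j+1}}\cup(X^\alpha\setminus D_j^{i_{j+1}}).$$
Every section of $H_{j+1}$ over $X_{\alpha,\alpha_j}$ has submeasure greater than $\theta$. By (d), the set $K=X^\alpha\setminus\bigcup_{j<N}H_{j+1}$ satisfies $\nu_\alpha(K)\leq\theta$.

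Fix $i\geq i_N$ and put
$$R=\bigcup_{j<N}(D_j^{i+1}\setminus D_j^{i_{j+1}}),\qquad
Y=E_i\setminus\bigcap_{j<N}D_j^{i+1}.$$
Then $\nu_\alpha(R)\leq\theta$. A point of $E_i\setminus(R\cup Y)$ belongs to every $D_j^{i_{j+1}}$. By disjointness it belongs to no $U_j^{i_{j+1}}$, so it lies in $K$. Thus $E_i\subseteq K\cup R\cup Y$.

It remains to estimate $Y$. We show by downward induction on $j\leq N$ that $\nu_{\alpha_j}(Y_u)\leq\theta$ whenever $u\in X_{\alpha,\alpha_j}$ and $u\har\alpha_l\in D_l^{i+1}$ for all $l<j$. For $j=N$ the section is empty. Let $j<N$. If $u\notin D_j^{i+1}$, use the inclusion $Y\subseteq U_j^{i+1}$. If $u\in D_j^{i+1}$, the statement for $j+1$ applies to every extension of $u$ in $X_{\alpha,\alpha_{j+1}}$, and we use (b).

For $j=0$ we get $\nu_\alpha(Y)\leq\theta$. So $\nu_\alpha(E_i)\leq3\cdot2^{-k}$ for all $i\geq i_N$.
\end{proof}

\section{Closed null sets and Cicho\'n's diagram}\label{sec:E}

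From now on $\kappa$ is a regular uncountable cardinal. Choose the factors $(X_\xi,\mu_\xi)$ so that each of the following occurs for unboundedly many $\xi<\kappa$, and nothing else occurs:
\begin{itemize}
\item the Cantor space with its usual measure (a \textit{measure coordinate}),
\item for each $m\geq1$, the set $m=\{0,\dots,m-1\}$ with the submeasure which is $1$ on all nonempty sets.
\end{itemize}
Apply Theorem \ref{product} and write $X=X^0$ and $\nu=\nu_0$. Let $\B$ be the Maharam algebra obtained by completing $\Clop(X)$. For $\alpha\leq\kappa$ let $\B_\alpha$ be the closure in $\B$ of the clopen sets determined below $\alpha$. It is a complete subalgebra, because $\B$ is ccc and monotone sequences converge in the metric.

Let $G\subseteq\B$ be generic over $V$ and put $G_\alpha=G\cap\B_\alpha$. The filter $G$ determines a point $z$ of the reinterpreted product, with $\val{\dot z\in Y}=Y$ for clopen $Y$. We note three facts.
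\begin{itemize}
\item[(F1)] Every set of fewer than $\kappa$ reals in $V[G]$ is contained in $V[G_\alpha]$ for some $\alpha<\kappa$.
\item[(F2)] Let $\alpha\leq\kappa$, let $\dot q$ be a $\B_\alpha$-name for an element of a countable set $Q\in V$, and let $\varepsilon>0$. Then there is a locally constant $g:X_{0,\alpha}\to Q$ such that $\nu(\val{\dot q\neq g(\dot z\har\alpha)})<\varepsilon$.
\item[(F3)] The values of $\bb$ and $\dd$ are the same in $V$ and $V[G]$.
\end{itemize}
For (F1), a name for a real uses countably many elements of $\B$, each of them is a limit of a sequence of clopen sets, and $\kappa$ remains regular. For (F2), take finitely many of the values $\val{\dot q=q}$ whose join has a small complement, and approximate them by disjoint clopen sets. For (F3), dominating and unbounded families from $V$ remain such, since $\B$ is $\baire$-bounding. Conversely, by the ccc, for every infinite $F\subseteq\baire$ in $V[G]$ there is $F'\in V$ of the same size such that each member of $F$ is bounded by a member of $F'$.

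\medskip

By a \textit{slalom} we mean a sequence $S$ of sets $S(k)\subseteq\omega$ with $|S(k)|\leq N_k$ for $k\geq1$. We say that $S$ \textit{captures} $f\in\baire$ if $f(k)\in S(k)$ for all but finitely many $k$, and that $S$ \textit{meets} $f$ if this holds for infinitely many $k$. The point of the next lemma is that the width $N_k$ does not depend on the bound $h$.

\begin{lemma}\label{slalom}
Let $\alpha<\kappa$ and let $h\in\baire\cap V$ have positive values. In $V[G]$ there is a slalom $S_{\alpha,h}$, with $S_{\alpha,h}(k)\subseteq h(k)$, which captures every $f\in V[G_\alpha]\cap\prod_kh(k)$.
\end{lemma}
\begin{proof}
For each $k\geq1$ choose coordinates $\alpha\leq\xi^k_1<\dots<\xi^k_{N_k}$ at which the factor is the set $h(k)$. Put
$$S_{\alpha,h}(k)=\{z(\xi^k_i):1\leq i\leq N_k\}.$$
Let $\dot f$ be a $\B_\alpha$-name for an element of $\prod_kh(k)$, and fix $k\geq2$. By (F2) there is a locally constant $g:X_{0,\alpha}\to h(k)$ with $\nu(\val{\dot f(k)\neq g(\dot z\har\alpha)})<2^{-k}$. Let
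$$H_i=\{x\in X:x(\xi^k_i)=g(x\har\alpha)\}.$$
By (a), each section of $H_i$ over $X_{0,\xi^k_i}$ has submeasure at least $1/2>2^{-k}$. Apply (d) with $\alpha_{i-1}=\xi^k_i$ and $\alpha_{N_k}=\xi^k_{N_k}+1$. We get $\nu(X\setminus\bigcup_iH_i)\leq2^{-k}$, and hence
$$\nu(\val{\dot f(k)\notin\dot S_{\alpha,h}(k)})\leq2^{-k+1}.$$
The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{corollary}\label{closednull}
For each $\alpha<\kappa$ the set $\cantor\cap V[G_\alpha]$ belongs to $\E$ in $V[G]$.
\end{corollary}
\begin{proof}
Choose $m_k$ with $N_k2^{-m_k}\to0$. Put $h(k)=2^{m_k}$ and identify it with the set of binary strings of length $m_k$. The sets
$$\{x\in\cantor:\forall k\geq n\ \ x\har m_k\in S_{\alpha,h}(k)\},\qquad n\geq1,$$
are closed and null. By Lemma \ref{slalom} they cover $\cantor\cap V[G_\alpha]$.
\end{proof}

\begin{lemma}\label{random}
Let $\langle C_n:n<\omega\rangle\in V[G_\alpha]$ be clopen subsets of $\cantor$, with $C_n$ of measure at most $2^{-n}$. If $\xi\geq\alpha$ is a measure coordinate, then $z(\xi)\in C_n$ for only finitely many $n$.
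\end{lemma}
\begin{proof}
By (F2), approximate a name for $C_n$, with error less than $2^{-n}$, by a locally constant function $g_n$ on $X_{0,\alpha}$ whose values are clopen sets of measure at most $2^{-n}$. By (a) and (b),
$$\nu(\{x\in X:x(\xi)\in g_n(x\har\alpha)\})\leq2^{-n}.$$
So $\nu(\val{\dot z(\xi)\in\dot C_n})\leq2^{-n+1}$ and the Borel--Cantelli lemma applies.
\end{proof}

We need the following classical facts, due to Bartoszy\'nski and Miller.

\begin{theorem}[{see \cite[Sections 2.3 and 2.4]{BaJu}}]\label{char}
Let $\theta$ be an infinite cardinal.
\begin{itemize}
\item[(i)] If for each $F\subseteq\baire$ with $|F|<\theta$ some slalom captures (respectively, meets) every member of $F$, then $\add(\N)\geq\theta$ (respectively, $\cov(\M)\geq\theta$).
\item[(ii)] If there are $\theta$ slaloms such that each $f\in\baire$ is captured (respectively, met) by one of them, then $\cof(\N)\leq\theta$ (respectively, $\non(\M)\leq\theta$).
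\end{itemize}
\end{theorem}

The usual formulations use slaloms of width $n$ for $\N$ and infinitely often equal functions for $\M$. To pass to them, apply the hypothesis to the functions $k\mapsto f\har N_{k+1}$. A slalom $S$ of such strings gives the sets $\{s(n):s\in S(k)\}$, of size at most $n$, for $N_k\leq n<N_{k+1}$. It also gives a single function which agrees at $N_k+i$ with the $i$-th element of $S(k)$, for all $k$ and $i<|S(k)|$.

\begin{proof}[Proof of Theorem \ref{main}]
The forcing $\B$ is ccc and $\baire$-bounding, and it preserves $\bb$ and $\dd$ by (F3). We work in $V[G]$.

By (F1) and Corollary \ref{closednull}, $\cov(\E)\leq\kappa\leq\non(\E)$. Every null set is contained in $\limsup_nC_n$ for some clopen sets $C_n$ of measure at most $2^{-n}$. So, by (F1) and Lemma \ref{random}, fewer than $\kappa$ null sets cannot cover the set of all $z(\xi)$ with $\xi$ a measure coordinate. Hence $\non(\N)\leq\kappa\leq\cov(\N)$. Since $\E\subseteq\N$, all four cardinals are equal to $\kappa$.

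Let $f\in V[G_\alpha]$ and apply Lemma \ref{slalom} to $\min\{f,h-1\}$. We see that $S_{\alpha,h}$ captures $f$ if $f(k)<h(k)$ for almost all $k$, and meets $f$ if $f(k)<h(k)$ for infinitely many $k$.

Take $F\subseteq\baire$ with $|F|<\kappa$, and $\alpha<\kappa$ with $F\subseteq V[G_\alpha]$. If $|F|<\bb$, some $h\in V$ eventually exceeds each member of $F$. If $|F|<\dd$, some $h\in V$ exceeds each member of $F$ infinitely often. Theorem \ref{char}(i) gives
$$\add(\N)\geq\min\{\kappa,\bb\},\qquad\cov(\M)\geq\min\{\kappa,\dd\}.$$
Now consider the slaloms $S_{\alpha,h}$ where $\alpha<\kappa$ and $h$ ranges over a dominating family of size $\dd$ from $V$, or over an unbounded family of size $\bb$ from $V$. Theorem \ref{char}(ii) gives
$$\cof(\N)\leq\max\{\kappa,\dd\},\qquad\non(\M)\leq\max\{\kappa,\bb\}.$$
The reverse inequalities come from Cicho\'n's diagram:
\begin{gather*}
\cov(\M)\leq\min\{\non(\N),\dd\},\qquad\add(\N)\leq\add(\M)\leq\min\{\cov(\M),\bb\},\\
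\non(\M)\geq\max\{\cov(\N),\bb\},\qquad\cof(\N)\geq\cof(\M)\geq\max\{\non(\M),\dd\}.
\end{gather*}

Finally, in $V$ the algebra $\B$ is ccc and has size at most $\kappa^{\aleph_0}$, so $\cc\leq(\kappa^{\aleph_0})^V$. Since $\cc\geq\kappa$, we also have $\cc=\cc^{\aleph_0}\geq(\kappa^{\aleph_0})^V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{laver}]
For (i), force $\bb=\dd=\cc=\lambda$ by a finite support iteration of Hechler forcing of length $\lambda$, and then apply Theorem \ref{main} to $\kappa$. For (ii), force $\bb=\dd=\cc=\kappa$ in the same way, and then apply Theorem \ref{main} to $\lambda$. In the intermediate models we have $\kappa^{\aleph_0}=\lambda$ and $\lambda^{\aleph_0}=\lambda$, respectively.
\end{proof}

\begin{remark}
By Hechler's theorem \cite[Section 2]{Blass}, the ground model can have any prescribed regular values $\aleph_1\leq\bb\leq\dd\leq\cc$. So Theorem \ref{main} also gives models of
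$$\aleph_1<\cov(\M)=\cov(\N)<\bb<\dd<\cc$$
and of
$$\aleph_1<\bb<\dd<\cov(\N)=\non(\N)<\cc.$$
In all our models $\cov(\N)=\non(\N)$. We do not know whether the construction can be modified to separate these two cardinals.
\end{remark}

\section{Strong measure zero sets}\label{sec:smz}

A set $A\subseteq\cantor$ has \textit{strong measure zero} if for every $h\in\baire$ there are strings $s_n\in2^{h(n)}$ such that each $x\in A$ extends some $s_n$. By splitting $\omega$ into infinitely many infinite sets, we may equivalently require that each $x\in A$ extends infinitely many $s_n$. We keep the notation of Section \ref{sec:E}. The next lemma uses both halves of the Fubini theorem.

\begin{lemma}\label{newreal}
Let $\alpha<\kappa$ and $x\in\cantor\cap(V[G]\setminus V[G_\alpha])$. There is $h\in\baire\cap V$ such that for every sequence $\langle s_n:n<\omega\rangle\in V[G_\alpha]$ with $s_n\in2^{h(n)}$, the point $x$ extends only finitely many $s_n$.
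\end{lemma}
\begin{proof}
Let $\dot x$ be a name for $x$ and put $b=\val{\dot x\notin V[\dot G_\alpha]}$. In $V$, let $\delta_m$ be the supremum of $\nu(b\wedge\val{\dot s\subseteq\dot x})$ over all $\B_\alpha$-names $\dot s$ for elements of $2^m$. It is enough to show that $\inf_m\delta_m=0$. Then we can choose $h$ with $\delta_{h(n)}<2^{-n}$ and apply the Borel--Cantelli lemma.

Suppose that $\delta_m>4t>0$ for all $m$. For $j<\omega$ choose a clopen $B_j\subseteq X$ and a locally constant $x_j:X\to2^j$ such that
\begin{equation}\label{approx}
\nu(b\triangle B_j)+\nu(\val{\dot x\har j\neq x_j(\dot z)})<t2^{-j-1}.
\end{equation}
For $s\in2^{<\omega}$ and $u\in X_{0,\alpha}$ put
$$Z_s=\bigcap_{j\leq|s|}\{y\in B_j:x_j(y)=s\har j\},\qquad T_u=\{s:\nu_\alpha((Z_s)_u)>t\}.$$
Each $T_u$ is a tree. The sets $D_m=\{u:T_u\cap2^m\neq\emptyset\}$ are clopen and decrease with $m$.

We claim that $\nu(D_m)>t$. Take a $\B_\alpha$-name $\dot s$ witnessing $\delta_m>4t$ and approximate it, with error less than $t$, by a locally constant $g:X_{0,\alpha}\to2^m$. By \eqref{approx}, the clopen set $Y=\{y\in X:y\in Z_{g(y\har\alpha)}\}$ satisfies $\nu(Y)>2t$. If $\nu_\alpha(Y_u)>t$, then $u\in D_m$. So the claim follows from \eqref{fubini}.

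For $u\in D_m$ let $\sigma_m(u)$ be the leftmost element of $T_u\cap2^m$. The set
$$W_m=\{y\in X:y\har\alpha\in D_m\mbox{ and }y\in Z_{\sigma_m(y\har\alpha)}\}$$
is clopen, and its sections over $D_m$ have submeasure greater than $t$. By (c) and the claim, $\nu(W_m)\geq t/2$. Hence $\limsup_mW_m\neq0$.

Force below this condition, and write $G$, $z$ and $x$ for the resulting objects. Then $z\har\alpha\in D_m$ for all $m$, and the sequence of strings $\sigma_m(z\har\alpha)$ belongs to $V[G_\alpha]$. These are the leftmost nodes on the levels of an infinite binary tree, so they converge to its leftmost branch $x'\in V[G_\alpha]$. Since $z\in W_m$ for infinitely many $m$, we have $z\in B_j$ and $x_j(z)=x'\har j$ for all $j$. By \eqref{approx} and the Borel--Cantelli lemma, it follows that $b\in G$ and $x=x'$. This contradicts the definition of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smz}]
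The assumptions give $\kappa^{\aleph_0}=\kappa$, so $\cc=\kappa$ in $V[G]$.

Suppose $A\subseteq\cantor$ and $|A|<\kappa$. By (F1), $A\subseteq V[G_\alpha]$ for some $\alpha<\kappa$. Since $\B$ is $\baire$-bounding, it suffices to check the definition of strong measure zero for increasing $h\in V$. Put $M_0=0$ and $M_k=N_1+\dots+N_k$. By Lemma \ref{slalom} there are sets $S(k)$ of at most $N_k$ strings of length $h(M_k)$ such that each $x\in A$ extends a member of $S(k)$ for almost all $k$. List the members of $S(k)$ with indices $n\in[M_{k-1},M_k)$, adding arbitrary strings if necessary, and restrict the $n$-th one to $h(n)$. This gives the required sequence.

Conversely, suppose $A$ has strong measure zero. For each $h\in\baire\cap V$ choose strings $s^h_n\in2^{h(n)}$ such that each point of $A$ extends infinitely many of them. There are only $\aleph_1<\kappa$ such $h$, so by (F1) all these sequences belong to one model $V[G_\alpha]$ with $\omega\leq\alpha<\kappa$. Lemma \ref{newreal} now shows that $A\subseteq V[G_\alpha]$. Therefore $|A|\leq(|\alpha|^{\aleph_0})^V<\kappa$.
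\end{proof}

\end{document}
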